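\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Partial ampleness is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\N{\mathbf{N}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\P{\mathbf{P}}
\def\one{\mathbf{1}}
\def\OO{\mathcal{O}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\X{\widetilde{X}}
\def\tnu{\widetilde{\nu}}
\def\Hom{\operatorname{Hom}}
\def\qed{\ QED }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

Whether a line bundle is ample can be settled by a finite computation. If it is ample, some multiple gives a projective embedding. If it is not, the Nakai--Moishezon criterion provides a subvariety on which its degree is at most zero. Searching for both at once is an algorithm \cite[section 10]{Yasuda}.

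We consider the same issue for partial ampleness. A line bundle $L$ on a complex projective variety $X$ is {\it $q$-ample} if, for every coherent sheaf $F$, the groups $H^i(X,F\otimes L^{\otimes m})$ with $i>q$ vanish for all large $m$. The case $q=0$ is ampleness. The notion comes from the work of Andreotti--Grauert, Sommese, and Demailly--Peternell--Schneider \cite{AG,Sommese,DPS}. Totaro proved that half of the algorithm above survives: when $L$ is $q$-ample, finitely many cohomology groups certify it \cite{Totaro}. He raised the problem of finding a numerical criterion for $q$-ampleness, like those of Kleiman and Nakai--Moishezon. He also recorded a question of Chen and Lazarsfeld, whether the $q$-ample cone of a Fano variety is the interior of a finite union of rational polyhedral cones.

There are positive results in special cases. The $q$-ample cones of simplicial toric varieties are polyhedral in this sense \cite{BOP}. A big line bundle is $q$-ample if it is $q$-ample on its augmented base locus \cite{Brown}. Ampleness on a general complete intersection of codimension $q$ implies $q$-ampleness \cite{Kuronya}.

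Our main result is that the other half of the algorithm does not exist. For every $q\geq 1$, there is a single smooth projective variety over $\Q$ on which no algorithm can decide whether a line bundle is $q$-ample (Theorem \ref{main}). More precisely, every recursively enumerable set is the set of $q$-ample terms of a computable sequence of line bundles on some such variety. So already for $q=1$ there is no criterion of Nakai--Moishezon type, meaning one whose failure always has a finite witness that can be checked. There is also no computable bound for the multiple of $L$ needed in Totaro's certificate. We do not exclude a criterion phrased in terms of limits of cycles; there is one for $q=\dim(X)-1$, by \cite{BDPP} and \cite[section 9]{Totaro}.

The same phenomenon occurs on Fano varieties, whose nef and pseudoeffective cones are rational polyhedral \cite{BCHM}. For some $q$, there is a smooth Fano hypersurface in a product of projective spaces on which $q$-ampleness is undecidable (Theorem \ref{fano}). Its $q$-ample cone is not a finite union of rational polyhedral cones, and cannot even be defined by finitely many polynomial inequalities with algebraic coefficients.

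Both results rest on a geometric fact: the complement of the pseudoeffective cone of any smooth projective $n$-fold can be read off from the 1-ample cone of an $(n+2)$-fold (Theorem \ref{slice}). The construction moves a cohomology group from degree $n$ down to degree 2. It is suggested by Klyachko's description of the cohomology of toric vector bundles \cite{Klyachko}.

To apply it, we need a variety on which pseudoeffectivity is undecidable, a possibility left open in \cite{Yasuda}. Sections \ref{algebraic} to \ref{threshold} construct one. We use a singular hypersurface which is quadratic in many variables, and the involutions that exchange the two roots in each variable. Cantat and Oguiso studied these involutions on general smooth hypersurfaces \cite{CO}. Such birational maps are a known source of unusual pseudoeffective classes \cite{Lesieutre,FLT}. We choose the equation so that the involutions run a counter machine on a set of valuations. A pseudoeffective threshold is then the sum of a series along the orbit, as with the dynamical degrees in \cite{BDJ}. We arrange that the terms of the series record nothing about the computation except whether it halts. Storing counters in the sizes of coordinates also appears in Moosbrugger's undecidability theorem for polynomial maps \cite{Moosbrugger}.

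\section{Notation}
\label{notation}

We work over $\C$. The varieties and line bundles in the main theorems are defined over $\Q$, because every general choice in their construction is subject to a Zariski open condition and can be made rationally. We write line bundles additively, and often omit pullbacks. A class in the real N\'eron--Severi space $N^1(X)$ is {\it pseudoeffective} if it is a limit of effective classes. A sum of classes pulled back from the factors of a product is pseudoeffective if and only if each of them is.

We use two results of Totaro. Let $X$ be a projective variety of dimension $n$, and let $O_X(1)$ be a sufficiently high multiple of an ample line bundle.

(T1) A line bundle $L$ is $q$-ample if and only if there is an $N>0$ such that $H^{q+i}(X,L^{\otimes N}(-n-i))=0$ for all $i\geq 1$ \cite[section 6]{Totaro}.

(T2) A line bundle $L$ is $(n-1)$-ample if and only if $-L$ is not pseudoeffective \cite[section 9]{Totaro}.

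Let $\N=\{0,1,2,\ldots\}$. A set $\Sigma\subset\N$ is {\it recursively enumerable} if it is the set of inputs on which some program halts. There are such sets for which membership is undecidable. A sequence of line bundles $L_a$, $a\in\N$, is {\it computable} if the $L_a$ are integer combinations of a fixed finite list of line bundles, with coefficients that are computable functions of $a$.

\section{Pseudoeffective cones and 1-ample cones}

In this section we express pseudoeffectivity in any dimension in terms of 1-ampleness. The top cohomology group of a line bundle is the quotient of a space of sections by a sum of subspaces. We attach these subspaces to disjoint exceptional curves on a surface, and the same quotient becomes an $H^2$.

\begin{lemma}
\label{surface}
Let $\rho:Y\to S$ be a morphism from a projective variety to a smooth projective surface, and let $L$ be a $\rho$-ample line bundle. Then $L$ is 2-ample. It is 1-ample if and only if, for every line bundle $G$ on $S$, we have $\Hom(\rho_*O(mL),G)=0$ for all large $m$.
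\end{lemma}

{\bf Proof. }For a coherent sheaf $F$ and $m$ large, relative Serre vanishing gives $H^i(Y,F(mL))=H^i(S,\rho_*(F(mL)))$. So $L$ is 2-ample. Every coherent sheaf on $Y$ is a quotient of a finite sum of line bundles $\rho^*G-jL$, and the kernel has no $H^3$ after twisting by $mL$ for $m$ large. Therefore $L$ is 1-ample if and only if $H^2(S,G\otimes\rho_*O(mL))=0$ for every $G$ and all large $m$. Now apply Serre duality on $S$. \qed

\begin{theorem}
\label{slice}
Let $Z$ be a smooth projective variety of dimension $n\geq 2$, with a very ample line bundle $B$. There is a smooth projective variety $Y$ of dimension $n+2$, with a morphism to $Z$, a morphism $\rho$ to a smooth projective surface $S$, and a line bundle $L_*$, such that the following holds. Let $M$ be a line bundle on $Z$ and $k$ a positive integer with $kB-M$ ample. Then $kL_*-M$ is $\rho$-ample, and it is 1-ample if and only if $M$ is not pseudoeffective.
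\end{theorem}

{\bf Proof. }Choose sections $f_0,\ldots,f_n$ of $B$ with smooth zero divisors and no common zero. Let $S$ be the blow-up of $\P^2$ at $n+1$ points, with exceptional curves $\Gamma_0,\ldots,\Gamma_n$, and let $\Gamma=\sum\Gamma_j$. Let $Y$ be the blow-up of $Z\times S$ along the disjoint smooth subvarieties $\{f_j=0\}\times\Gamma_j$, with total exceptional divisor $E$. Define
$$L_*=(n+1)B+\Gamma-2E.$$
Let $L=kL_*-M$ and $A=(n+1)kB-M$. Then
$$L=A+k\Gamma-2kE=2k(B-E)+\big((n-1)kB-M\big)+k\Gamma.$$
Write $u$ for a local equation of $\Gamma_j$. The ideal of the center is $(f_j,u)$, and so $B-E$ is generated by its sections locally over $S$. It is also ample relative to $Z\times S$. Hence its sum with any ample $\Q$-divisor from $Z$ is $\rho$-ample. Since $(n-1)kB-M$ is ample, $L$ is $\rho$-ample.

Let $V_m=H^0(Z,mA)$ and $\EE_m=\rho_*O(mL)$. Outside $\Gamma$, we have $\EE_m=V_m\otimes O_S$. Near $\Gamma_j$, the sections of $\EE_m$ are the elements $u^{-km}s$, where $s$ is a section of $V_m\otimes O_S$ which lies in the ideal $(f_j,u)^{2km}$ on $Z\times S$.

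Fix an integer $c\geq 1$, and take $m$ large. Let $V_{m,j}\subset V_m$ be the subspace of sections divisible by $f_j^{km+c}$. The Koszul complex of these powers is an exact sequence
$$0\to O(-mM-(n+1)cB)\to\cdots\to O(mA-(km+c)B)^{\oplus n+1}\to O(mA)\to 0.$$
Each term after the first is a sum of copies of $m((n+1-i)kB-M)-icB$ for some $0\leq i\leq n$. These have no higher cohomology for $m$ large. So
\begin{equation}
V_m\Big/\sum_j V_{m,j}\cong H^n(Z,-mM-(n+1)cB).
\label{koszul}
\end{equation}

Suppose that $M$ is not pseudoeffective, and let $G$ be a line bundle on $S$. The space $U=H^0(S-\Gamma,G)$ has finite dimension, because $S-\Gamma$ is the complement of a finite set in $\P^2$. Choose $c$ so that no nonzero element of $U$ vanishes to order at least $c$ along any $\Gamma_j$. A homomorphism $\EE_m\to G$ is determined by a linear map $\ell:V_m\to U$. For $s\in V_{m,j}$, the element $u^{-c}s$ is a local section of $\EE_m$. So $\ell(s)$ vanishes to order at least $c$ along $\Gamma_j$, and hence is zero. The group (\ref{koszul}) vanishes for $m$ large by (T2), and so $\ell=0$. By Lemma \ref{surface}, $L$ is 1-ample.

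Conversely, suppose that $L$ is 1-ample. Fix $c$, and let $\ell:V_m\to\C$ be a linear form that vanishes on every $V_{m,j}$. Since
$$(f_j,u)^{2km}\subset (f_j^{km+c},u^{km-c}),$$
a local section of $\EE_m$ near $\Gamma_j$ lies in $V_{m,j}\otimes u^{-km}O_S+V_m\otimes u^{-c}O_S$. So $\ell$ defines a homomorphism $\EE_m\to O_S(c\Gamma)$. By Lemma \ref{surface}, $\ell=0$ for $m$ large. Thus, for every $c$, the group (\ref{koszul}) vanishes for $m$ large. Every coherent sheaf on $Z$ is a quotient of a sum of line bundles $-(n+1)cB$, and $H^n$ is right exact. So $-M$ is $(n-1)$-ample, and $M$ is not pseudoeffective by (T2). \qed

\section{Divisors with algebraic coefficients}
\label{algebraic}

The classes that we will construct have irrational coefficients. In this section we replace them by line bundles on a larger variety. The use of split projective bundles and abelian varieties to produce irrational numbers is due to Cutkosky \cite{Cutkosky}.

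\begin{lemma}
\label{box}
Let $e_1,\ldots,e_p$ be line bundles on a smooth projective variety $W$. Let $Z$ be the fiber product over $W$ of the bundles $P(O\oplus e_i)$, with tautological line bundles $\eta_i$. For a line bundle $D$ on $W$ and $a_i\in\N$, the line bundle $D+\sum a_i\eta_i$ is pseudoeffective if and only if $D+\sum u_ie_i$ is pseudoeffective on $W$ for some real numbers $0\leq u_i\leq a_i$.
\end{lemma}

{\bf Proof. }Since $\eta_i$ and $\eta_i-e_i$ are effective, so is $a_i\eta_i-u_ie_i$. This gives one direction. For the other, choose $A$ on $W$ with $A+\sum\eta_i$ ample. For rational $\epsilon>0$, some multiple of $D+\epsilon A+\sum(a_i+\epsilon)\eta_i$ has a nonzero section. Pushing forward to $W$, we find that $D+\epsilon A+\sum u_ie_i$ is pseudoeffective for some $0\leq u_i\leq a_i+\epsilon$. Let $\epsilon$ tend to zero and take a convergent subsequence. \qed

\begin{lemma}
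\label{rational}
Let $D_1,\ldots,D_e$ be line bundles on a smooth projective variety $\X$. Let $\lambda\geq 2$ be a real algebraic integer of degree $g$ whose other conjugates have absolute value at most 1. There is a smooth projective variety $Z$ with the following property. Given rational numbers $b_{ij}$, one can compute a line bundle on $Z$, as a combination of a fixed finite list, which is pseudoeffective if and only if
$$\Delta=\sum_{i=1}^e\sum_{j=0}^{g-1}b_{ij}\lambda^jD_i$$
is pseudoeffective on $\X$.
\end{lemma}

{\bf Proof. }After adding the $-D_i$ to the list and clearing denominators, we can assume that $b_{ij}\in\N$. Let $v$ be the column vector $(1,\lambda,\ldots,\lambda^{g-1})$, and let $U$ be the integer companion matrix with $Uv=\lambda v$. For a real symmetric matrix $P=(P_{kl})_{0\leq k,l<g}$, let $P'=UPU^T-2P$.

We claim that $P$ and $P'$ are both positive semidefinite if and only if $P$ is a nonnegative multiple of $vv^T$. Such a multiple has $P'=(\lambda^2-2)P$. Conversely, let $\ell$ be a complex row vector with $\ell U=\mu\ell$ and $\mu\neq\lambda$. Then $\ell P'\bar\ell^T=(|\mu|^2-2)\,\ell P\bar\ell^T$. If both matrices are semidefinite, it follows that $\ell P=0$. These vectors $\ell$ span the annihilator of $v$, which proves the claim.

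Let $J$ be the $g$th power of an elliptic curve. Integer symmetric matrices define line bundles on $J$ in the usual way. The class of a real symmetric matrix is pseudoeffective exactly when the matrix is positive semidefinite. Let $W=\X\times\prod_{i,j}(J\times J)$. To a collection of symmetric matrices $P^{ij}$, assign the class on $W$ which is $(P^{ij},(P^{ij})')$ on the factor $(i,j)$ and is $\sum_{i,j}P^{ij}_{0j}D_i$ on $\X$. This assignment is linear and integral.

Fix an integer $c\geq\lambda^{2g}$. Require that $P^{ij}_{00}=b_{ij}$, and that the other entries of $P^{ij}$ lie in $[-cb_{ij},cb_{ij}]$. The resulting classes form a box as in Lemma \ref{box}, whose directions do not depend on the $b_{ij}$. By the claim, a class in the box can be pseudoeffective only when $P^{ij}=b_{ij}vv^T$ for all $i,j$. That class is in the box, and it is pseudoeffective if and only if $\Delta$ is. Apply Lemma \ref{box}. \qed

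\section{Counter machines}

Birational maps are invertible, and so we need a model of computation built from invertible steps. A {\it state} consists of bits $\beta\in\{\pm1\}^b$ and counters $\kappa\in\N^r$. Let $I(\kappa)=\{j:\kappa_j=0\}$. We use two kinds of operation.

A {\it switch} multiplies one bit by a sign $\chi$, where $\chi$ is a function of the other bits and of $I(\kappa)$.

A {\it move} adds $\delta\in\{-1,0,1\}$ to one counter, where $\delta$ is a function of the bits.

Every permutation of $\{\pm1\}^b$ is a product of switches. Indeed, transposing the two ends of an edge of the cube is a switch, and the edges form a connected graph.

\begin{lemma}
\label{machine}
Let $\Sigma\subset\N$ be recursively enumerable. For some $b$ and $r$, there are a finite sequence $T$ of switches and moves, an element $\beta^0\in\{\pm1\}^b$, and a set $\HH\subset\{\pm1\}^b$ defined by a condition not involving the first bit, with the following property. Start at the state $(\beta^0,(a,0,\ldots,0))$ and repeat $T$ forever. Then no counter ever becomes negative, and $a\in\Sigma$ if and only if the bits lie in $\HH$ after some number of repetitions.
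\end{lemma}

{\bf Proof. }We walk around the tree of configurations of an ordinary machine, following Lange--McKenzie--Tapp \cite{LMT}.

The set $\Sigma$ is the halting set of a counter machine, with the input in the first counter and the other counters initially zero \cite[Chapter 11]{Minsky}. The machine has finitely many locations, including an initial location and a different halting location. At every location except the halting one, it does one of two things. It may add 1 to a counter and go to a given location. Or it may test a counter, go to a given location if the counter is zero, and otherwise subtract 1 and go to another given location. Add a new counter which increases at every step. The machine is now a finite set of rules. Each rule has a source location, a target location, a vector $\delta\in\{-1,0,1\}^r$ to be added to $\kappa$, and possibly a condition $\kappa_j=0$ or $\kappa_j>0$.

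Consider the graph whose vertices are the pairs (location, $\kappa$), with an edge for each possible step. Each vertex has at most one outgoing edge and finitely many incoming edges, and the new counter increases along edges. So the graph is a forest. If the machine does not halt from a given vertex, then its component contains no vertex at the halting location. If it does halt, then the component consists of the vertices that lead to the final vertex. In that case the component is finite, since the new counter bounds the length of a path to the final vertex.

Give each rule two {\it ports}: a port $u$ at its source, with $\delta(u)=\delta$, and a port $\bar u$ at its target, with $\delta(\bar u)=-\delta$. Set $\bar{\bar u}=u$. Call a pair $(u,\kappa)$ {\it open} if the graph has an edge with the end $u$ at the vertex (location of $u$, $\kappa$). This depends only on $u$ and $I(\kappa)$. For a source port, it is the condition of the rule. For a target port, it says that the counters increased by the rule are positive, and that $\kappa_j=0$ if that is the condition of the rule. If $(u,\kappa)$ is open, then so is $(\bar u,\kappa+\delta(u))$.

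Order the ports at each location cyclically, and write $u^+$ for the successor of $u$. Define
$$T(u,\kappa)=\begin{cases}(\bar u^+,\kappa+\delta(u))&\text{if $(u,\kappa)$ is open,}\\ (u^+,\kappa)&\text{otherwise.}\end{cases}$$
This is the walk around the boundary of a plane tree. It stays in one component, and it visits every vertex if the component is finite. So, starting from a port at the initial location, it reaches a port at the halting location exactly when $a\in\Sigma$.

It remains to write $T$ in terms of switches and moves. Encode the ports as distinct values of $(\beta_2,\ldots,\beta_b)$, and start with $\beta_1=1$. Change the sign of $\beta_1$ if $(u,\kappa)$ is open. If now $\beta_1=-1$, add $\delta(u)$ to $\kappa$ one counter at a time, and then replace $u$ by $\bar u$. Change the sign of $\beta_1$ if the current pair is open, which restores $\beta_1=1$. Finally, replace the port by its successor. Each step is a switch, a move, or a permutation of $\{\pm1\}^b$. \qed

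\section{A hypersurface with many involutions}
\label{hypersurface}

Fix $\Sigma$, $T$, $\beta^0$, and $\HH$ as in Lemma \ref{machine}. In this section we translate each operation into Laurent polynomials, and combine them into one equation. A polynomial $\alpha x+\gamma/x$ is preserved by $x\mapsto\gamma/(\alpha x)$. The ratio $\gamma/\alpha$ will carry out the computation, whereas the pseudoeffective threshold will depend only on the product $\alpha\gamma$.

Let $K=\C((t))$, with valuation $v$ and ring of integers $\OO$. Write $f\approx g$ if $f\in g(1+t^2\OO)$. Introduce a variable $w_i$ for each bit, and six variables $s_{j1},\ldots,s_{j6}$ for each counter. A {\it position} $\xi$ assigns $\pm1$ to each $w_i$ and a value $t^{2m}$ with $m\in\N$ to each $s_{jl}$. We require the six numbers $m$ belonging to one counter to differ by at most 1. A state $(\beta,\kappa)$ gives the position $w_i=\beta_i$, $s_{jl}=t^{2\kappa_j}$.

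Call a Laurent monomial {\it admissible} if its exponents lie in $\{-1,0,1\}$ and, for each counter, the sum of the six exponents is nonnegative. A Laurent polynomial is admissible if its monomials are. At most three of the six exponents can be $-1$. So, at every position, however large the counters are,
\begin{equation}
v(\text{admissible monomial})\geq -6r.
\label{bounded}
\end{equation}

A {\it gate} is an admissible Laurent polynomial $\alpha x+\gamma/x$, where $x$ is one of the variables, $\alpha$ and $\gamma$ do not involve $x$, and the coefficients are polynomials in $\Q[t]$ of degree at most 2. Let $\xi$ and $\xi'$ be positions which agree except possibly in their values $\xi_x$ and $\xi'_x$ at $x$. The gate {\it takes $\xi$ to $\xi'$ with cost $\phi$} if, whenever all the variables are $\approx\xi$,
$$\gamma/\alpha\approx\xi_x\xi'_x,\qquad v(\alpha\gamma)=2\phi,\qquad v(\alpha x)\leq 2,\qquad v(\gamma/x)\leq 2.$$
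The gate then also takes $\xi'$ to $\xi$, with the last two inequalities interchanged.

Let $e(x)=(x+2+x^{-1})/4$. We have $e(x)=(x+1)^2/(4x)$ and $e(x)-1=(x-1)^2/(4x)$. For a function $\psi$ of some of the bits with values in $\Q[t]$, define
$$[\psi]=\sum_\beta\psi(\beta)\prod_i e(\beta_iw_i),$$
where the sum and product involve only those bits. If $w\approx\beta$, then $[\psi]\equiv\psi(\beta)\pmod{t^4}$. We now define three kinds of gate, each starting at the position of a state $(\beta,\kappa)$.

{\it Switches.} For a switch of the $i$th bit by $\chi$, take $x=w_i$, $\alpha=1$, and
$$\gamma=\sum_{I\subset\{1,\ldots,r\}}[\chi(\,\cdot\,,I)]\prod_{j\in I}s_{j1}\prod_{j\notin I}(1-s_{j1}).$$
Modulo $t^2$, the variable $s_{j1}$ is 1 if $\kappa_j=0$ and is 0 otherwise. So $\gamma\approx\chi$, and the gate performs the switch with cost 0.

{\it Moves.} A move of the $j$th counter by $\delta$ uses six gates in succession:
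\begin{align*}
x&=s_{j1},& \alpha&=[t^{1-\delta}]/s_{j2},& \gamma&=[t^{1+\delta}]\,s_{j2};\\
x&=s_{jl},& \alpha&=[t^{1+\delta}]/s_{j1},& \gamma&=[t^{1-\delta}]\,s_{j1}\qquad (l=2,\ldots,6).
\end{align*}
Suppose that $\kappa_j+\delta\geq0$. We have $[t^{1\pm\delta}]\approx t^{1\pm\delta}$, because the exponent is at most 2. For the first gate, $\gamma/\alpha\approx t^{2\delta+4\kappa_j}$. For the others, $\gamma/\alpha\approx t^{-2\delta+4(\kappa_j+\delta)}$, which is the same. So each gate changes its variable from $t^{2\kappa_j}$ to $t^{2(\kappa_j+\delta)}$. In all six cases $v(\alpha x)=1-\delta$ and $v(\gamma/x)=1+\delta$. Thus each gate has cost 1, whatever the value of $\delta$.

{\it The probe.} Let $\epsilon(\beta)$ be 0 for $\beta\in\HH$ and 1 otherwise. Take $x=w_1$ and $\alpha=\gamma=[t^\epsilon]$. This gate leaves the position unchanged, with cost $\epsilon(\beta)$.

Make a list of gates $\Phi_1,\ldots,\Phi_G$. It starts with the six gates of the move that adds 1 to the first counter; these will load the input. Next comes the probe, and then the gates for $T$ in order. For each $g$, introduce one more variable $c_g$, called a {\it clock}, which will turn the gate $\Phi_g$ on and off. From now on, positions also assign $\pm1$ to each clock. A clock may have any exponent in $\{-1,0,1\}$ in an admissible monomial, and (\ref{bounded}) still holds. Write $x_1,\ldots,x_n$ for all the variables $w_i$, $s_{jl}$, and $c_g$.

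Let $R=6r+4$ and
$$\Phi=\sum_g(c_g-c_g^{-1})+t^{2R}\sum_g e(c_g)\Phi_g.$$
Let $t=t_1,t_2,t_3$ be affine coordinates on $\P^3$, and let $z$ be an affine coordinate on $\P^1$. Let $\Psi_0$ and $\Psi_1$ be general admissible Laurent polynomials whose coefficients are forms of degree $3R$ in $t_1,t_2,t_3$. The polynomial
$$F=x_1\cdots x_n\,(\Phi-z+\Psi_0+z\Psi_1)$$
defines a hypersurface
$$X\subset(\P^1)^n\times\P^3\times\P^1$$
of multidegree $(2,\ldots,2,3R,1)$. In homogeneous coordinates $[x_i:y_i]$ on the $i$th factor, write $F=F_2x_i^2+F_1x_iy_i+F_0y_i^2$.

\begin{lemma}
\label{normal}
The hypersurface $X$ is normal and irreducible. For each $i$, the locus $F_0=F_1=F_2=0$ has codimension at least 2 in $X$.
\end{lemma}

{\bf Proof. }The polynomial $F$ is a general member of a translate of the vector space $\Lambda$ of polynomials $x_1\cdots x_n(\Psi_0+z\Psi_1)$. The monomials in $x$ that occur in $\Lambda$ are those with exponents in $\{0,1,2\}$ and total degree at least 6 in the variables of each counter.

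Fix $i$, and consider the product of all factors except the $i$th. Call a point of this product bad if $t_1=t_2=t_3=0$, or if three variables of one counter vanish. The bad locus has codimension 3. At a point which is not bad, at least three variables of each counter are nonzero (possibly $\infty$), and we can give them exponent 2. So there is a monomial, nonzero at that point, whose products with $x_i^2$, $x_iy_i$, and $y_i^2$ all lie in $\Lambda$.

Thus, outside the bad locus, $F_0=F_1=F_2=0$ imposes three independent conditions on $F$. For general $F$, this locus has codimension at least 3 in the ambient space. The base locus of $\Lambda$ also has codimension at least 3, and $X$ is smooth outside it by Bertini. So $X$ is a hypersurface which is smooth in codimension 1, and hence is normal. It is connected because it is ample. \qed

Let $\widehat X$ be the inverse image of $X$ in $(\A^2-0)^n\times(\A^4-0)\times(\A^2-0)$. On $\widehat X$, the factorization
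$$F_2U^2+F_1UV+F_0V^2=(y_iU-x_iV)(y_i'U-x_i'V)$$
defines regular functions $x_i'$ and $y_i'$, with $x_ix_i'=F_0$ and $y_iy_i'=F_2$. Replacing $(x_i,y_i)$ by $(x_i',y_i')$ is an involution $\iota_i$ of the open set $(F_0,F_1,F_2)\neq0$ in $\widehat X$. By Lemma \ref{normal}, $\iota_i^*$ is an automorphism of the ring of regular functions on $\widehat X$. The homogeneous pieces of this ring are the spaces of sections on $X$ of the line bundles from the ambient space.

Let $H_j$ be $O(1)$ from the $j$th factor for $1\leq j\leq n$, and let $H_0$ be $O(3R,1)$ from $\P^3\times\P^1$. The functions $x_i'$ and $y_i'$ have degree $H_0-H_i+2\sum_{j\neq 0,i}H_j$. For $d\in\R^n$, define
$$D(d)=\sum_{j=1}^n d_jH_j+\frac{\sum_j d_j}{2n-4}H_0,
\qquad
(\sigma_id)_j=\begin{cases}-d_i&\text{if }j=i,\\ d_j+2d_i&\text{if }j\neq i.\end{cases}$$
The reflection $\sigma_i$ increases $\sum d_j$ by $(2n-4)d_i$. So, for $d\in(2n-4)\Z^n$, we have an isomorphism
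$$\iota_i^*:H^0(X,D(d))\to H^0(X,D(\sigma_id)).$$
For $\one=(1,\ldots,1)$, the class $D(\one)$ is ample.

\section{Orders of vanishing}

We now attach a divisorial valuation on $X$ to each position, and show that the involutions move these valuations as the gates prescribe.

Let $r_j=R$ if $x_j$ is a clock, and $r_j=2$ otherwise. For a position $\xi$, define a birational map $\psi_\xi:\A^1\times\A^{n+2}\dashrightarrow X$, in coordinates $(t,u)$, by
$$x_j=\xi_j(1+t^{r_j}u_j),\qquad (t_1,t_2,t_3)=(t,tu_{n+1},tu_{n+2}),\qquad z=\frac{\Phi+\Psi_0}{1-\Psi_1}.$$
By (\ref{bounded}), $\Phi$ is regular along $t=0$, and $\Psi_0$ and $\Psi_1$ vanish there. So $\psi_\xi$ maps a neighborhood of $\{t=0\}$ to the affine chart with coordinates $x_j,t_j,z$. On this chart, we view a section of $D(d)$ as a function, by setting the remaining homogeneous coordinates equal to 1.

Let $\BB(\xi)\subset X(K)$ be the set of points $\psi_\xi(t,u)$ with $u\in\OO^{n+2}$. For a nonzero section $s$ of $D(d)$, define
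$$\nu_\xi(s)=\min_{p\in\BB(\xi)}v(s(p)),\qquad \tnu_\xi(s)=\nu_\xi(s)-\frac12\sum_jd_jv(\xi_j).$$
Thus $\nu_\xi(s)$ is the order of vanishing of $\psi_\xi^*s$ along the divisor $t=0$. Let $|\xi|=\max_jv(\xi_j)$, and fix a norm on $\R^n$.

\begin{lemma}
\label{bound}
There is a constant $C$ such that $|\tnu_\xi(s)|\leq C(1+|\xi|)\|d\|$ for all positions $\xi$, all $d$, and all nonzero sections $s$ of $D(d)$.
\end{lemma}

{\bf Proof. }For general $u\in\C^{n+2}$, the map $t\mapsto\psi_\xi(t,u)$ extends to a morphism $\P^1\to X$, along which $s$ vanishes to order exactly $\nu_\xi(s)$ at $t=0$. So $\nu_\xi(s)$ lies between 0 and the degree of $D(d)$ on this curve. Each coordinate is a rational function of $t$ of degree at most a constant times $1+|\xi|$. This bounds $\nu_\xi(s)$, and hence $\tnu_\xi(s)$. \qed

\begin{lemma}
\label{step}
Let $\xi$ and $\xi'$ be positions which agree except possibly at $x_i$. Suppose that one of the following holds.

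(a) The variable $x_i$ is a clock, and $\xi_i'=-\xi_i$. Let $\omega=0$.

(b) The clock $c_g$ has the value $1$, all other clocks have the value $-1$, and $\Phi_g=\alpha x_i+\gamma/x_i$ takes $\xi$ to $\xi'$ with cost $\phi$. Let $\omega=2R+\phi$.

Then every nonzero section $s$ of $D(d)$ satisfies
$$\tnu_\xi(\iota_i^*s)=\tnu_{\xi'}(s)+\omega d_i.$$
\end{lemma}

{\bf Proof. }Write $F/(x_1\cdots x_n)=Px_i+P_0+Q/x_i$, with $P,P_0,Q$ not involving $x_i$. In affine coordinates, $\iota_i$ replaces $x_i$ by $Q/(Px_i)$. We evaluate at a point $p$ of $\BB(\xi)$, using (\ref{bounded}) and the fact that $z\in\OO$.

In case (a), every monomial term of $\Phi+\Psi_0+z\Psi_1$ outside $\sum(c_g-c_g^{-1})$ has valuation at least $2R-6r\geq R$. So $P\equiv1$ and $Q\equiv-1$ modulo $t^R$.

In case (b), $e(c_g)\equiv1$ and $e(c_h)\equiv0$ modulo $t^{2R}$ for $h\neq g$. The terms from $\Psi_0$ and $\Psi_1$ have valuation at least $3R-6r=2R+4$. Therefore
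$$Px_i\equiv t^{2R}\alpha x_i,\qquad Q/x_i\equiv t^{2R}\gamma/x_i\pmod{t^{2R+4}}.$$
Since $\alpha x_i$ and $\gamma/x_i$ have valuation at most 2, it follows that $P\approx t^{2R}\alpha$ and $Q\approx t^{2R}\gamma$.

In both cases, $\iota_i$ maps $\BB(\xi)$ into $\BB(\xi')$, and $v(PQ)=2\omega$. The hypotheses are symmetric in $\xi$ and $\xi'$. So $\iota_i$ is a bijection from $\BB(\xi)$ to $\BB(\xi')$.

Lift $p$ to $\widehat X$ as above, with $y_j=1$ for all $j$. Its image under $\iota_i$ is the corresponding lift of $\iota_i(p)$, with the $i$th pair of coordinates multiplied by $F_2=P\prod_{j\neq i}x_j$. Since $v(Q/P)=v(\xi_i)+v(\xi_i')$, we get
$$\nu_\xi(\iota_i^*s)=\nu_{\xi'}(s)+d_i\Big(\omega-\frac{v(\xi_i)+v(\xi_i')}{2}+\sum_{j\neq i}v(\xi_j)\Big).$$
Subtracting $\frac12\sum_j(\sigma_id)_jv(\xi_j)$ from both sides gives the lemma. \qed

\section{A pseudoeffective threshold}
\label{threshold}

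In this section we compute a pseudoeffective threshold exactly, as a sum over all steps of the computation.

To a gate $\Phi_g$ with variable $x$, assign the three-letter word $c_g,x,c_g$. We identify each variable with its index in $\{1,\ldots,n\}$. Let $W_0$ be the concatenation of these words for the first six gates, and let $W_1=j_1\cdots j_\ell$ be the concatenation for the remaining gates. For $a\in\N$, consider the infinite word
$$W_0^aW_1W_1W_1\cdots=i_1i_2i_3\cdots.$$
Consecutive letters are distinct. Let $k_0=18a$ be the length of $W_0^a$.

Let $\xi^0$ be the position of the state $(\beta^0,0)$, with all clocks equal to $-1$. Each three-letter word turns on a clock, applies its gate, and turns the clock off. So the infinite word loads the input $a$, and then repeats the probe and $T$ forever. We get positions $\xi^k$ such that Lemma \ref{step} applies to $\xi^{k-1}$, $\xi^k$, and $i_k$, with a number $\omega_k\geq0$. Clearly $|\xi^k|\leq 2k$.

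Define $\bar\omega_k$ in the same way as $\omega_k$, except that the probe is always given cost 1. The numbers $\bar\omega_k$ can be read from the word without running the machine, and they have period $\ell$ for $k>k_0$. By Lemma \ref{machine},
\begin{equation}
\omega_k\leq\bar\omega_k,\quad\text{with equality for all $k$ if and only if $a\notin\Sigma$.}
\label{halt}
\end{equation}

\begin{lemma}
\label{eigen}
The integer matrix $\sigma=\sigma_{j_1}\cdots\sigma_{j_\ell}$ has a simple eigenvalue $\lambda\geq3$, and its other eigenvalues have absolute value at most 1. The limit $d^+=\lim_m\lambda^{-m}\sigma^m\one$ is nonzero and lies in $\Q(\lambda)^n$. Define vectors $d^k$ for $k\geq 0$ by $d^{k_0}=d^+$ and $d^{k-1}=\sigma_{i_k}d^k$. Then the numbers $\mu_k=(d^k)_{i_k}$ are positive, and $\mu_{k+\ell}=\mu_k/\lambda$ for $k>k_0$.
\end{lemma}

{\bf Proof. }Consider the cones
$$C_j=\{d\in\R^n: d_j\leq0\text{ and }d_j+d_l\geq0\text{ for all }l\neq j\}.$$
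Call $-d_j$ the size of an element of $C_j$. We have $\sigma_j\one\in C_j$, with size 1. For $d\in C_j$ and $i\neq j$, the vector $\sigma_id$ lies in $C_i$ and has size $d_i\geq-d_j$. If $l$ differs from both $i$ and $j$, then $\sigma_l\sigma_id$ has size $d_l+2d_i\geq-3d_j$. Since $W_1$ contains three consecutive distinct letters, $\sigma^m\one$ has size at least $3^m$. So $\sigma$ has spectral radius $\lambda\geq3$.

The reflections $\sigma_i$ preserve the quadratic form $(\sum d_j)^2-(n-2)\sum d_j^2$, of signature $(1,n-1)$. They also preserve the component of its positive cone that contains $\one$. So $\sigma$ is a hyperbolic isometry. It has simple eigenvalues $\lambda$ and $\lambda^{-1}$ with isotropic eigenvectors, and its other eigenvalues lie on the unit circle. The vector $\one$ has positive square, and so it is not orthogonal to the eigenvector for $\lambda^{-1}$. Hence its projection $d^+$ to the eigenline for $\lambda$ is nonzero. This projection is defined over $\Q(\lambda)$, and $d^{k+\ell}=d^k/\lambda$ for $k\geq k_0$.

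The vector $d^{k-1}$ is a limit of positive multiples of vectors $\sigma_{i_k}\cdots\sigma_{i_{k'}}\one$. So it lies in $C_{i_k}$, with size $\mu_k$. Therefore $\mu_1\geq\mu_2\geq\cdots\geq0$. If some $\mu_k$ were zero, then the sequence $d^k$ would be eventually constant, contrary to $d^{k+\ell}=d^k/\lambda\neq0$. \qed

Choose a resolution $\pi:\X\to X$ with a prime divisor $E$ that realizes the divisorial valuation given by $\psi_{\xi^0}$. Then $\tnu_{\xi^0}(s)=\nu_{\xi^0}(s)$ is the order of $\pi^*s$ along $E$. Note that $\X$, $E$, and $\lambda$ do not depend on $a$.

\begin{theorem}
\label{series}
The class $\pi^*D(d^0)-\theta E$ is pseudoeffective if and only if
$$\theta\leq\sum_{k\geq1}\omega_k\mu_k.$$
\end{theorem}

{\bf Proof. }Write $\tau$ for the sum, which converges because the $\omega_k$ are bounded. Let $s_0$ be a nonzero section of $D(e^0)$, and let $s_k=\iota_{i_k}^*s_{k-1}$. This is a section of $D(e^k)$, where $e^k=\sigma_{i_k}e^{k-1}$. Since $s_{k-1}=\iota_{i_k}^*s_k$, Lemmas \ref{step} and \ref{bound} give
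\begin{equation}
\Big|\nu_{\xi^0}(s_0)-\sum_{j=1}^k\omega_j(e^j)_{i_j}\Big|=|\tnu_{\xi^k}(s_k)|\leq C(1+2k)\|e^k\|.
\label{telescope}
\end{equation}

First take $k=k_0+m\ell$ and $e^k=(2n-4)\one$. Choose any nonzero section $s_k$ of $D(e^k)$; it determines $s_0$. For each fixed $j$, the vector $e^j/((2n-4)\lambda^m)$ tends to $d^j$ as $m\to\infty$. All terms of the sum in (\ref{telescope}) are nonnegative, by the proof of Lemma \ref{eigen}. The error grows at most linearly in $m$. Therefore
$$\liminf_{m\to\infty}\frac{\nu_{\xi^0}(s_0)}{(2n-4)\lambda^m}\geq\tau.$$
So $\pi^*D(d^0)-\theta E$ is a limit of effective classes for every $\theta<\tau$, and hence also for $\theta=\tau$.

Conversely, suppose that $\pi^*D(d^0)-\theta E$ is pseudoeffective, with $\theta>0$. The class $\pi^*D(\one)$ is big, and the big cone is open. So there are rational pairs $(e,\theta')$ arbitrarily close to $(d^0,\theta)$ such that $\pi^*D(e)-\theta'E$ is big. Since $X$ is normal, some multiple $D(me)$ has a nonzero section $s_0$ with $\nu_{\xi^0}(s_0)\geq m\theta'$. Apply (\ref{telescope}), divide by $m$, and let $(e,\theta')$ tend to $(d^0,\theta)$ with $k$ fixed. This gives
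$$\theta\leq\sum_{j=1}^k\omega_j\mu_j+C(1+2k)\|d^k\|.$$
The vectors $d^k$ tend to zero exponentially fast, and so $\theta\leq\tau$. \qed

\begin{corollary}
\label{psef}
For every recursively enumerable set $\Sigma\subset\N$, there are a smooth projective variety $Z$ over $\Q$ and a computable sequence of line bundles $M_a$ on $Z$ such that $M_a$ is pseudoeffective if and only if $a\notin\Sigma$.
\end{corollary}

{\bf Proof. }Let $\theta_a=\sum_k\bar\omega_k\mu_k$. This is a finite sum plus a geometric series with ratio $1/\lambda$. So $\theta_a$ and the coordinates of $d^0$ are elements of $\Q(\lambda)$ that can be computed from $a$. Every $\mu_k$ is positive. By (\ref{halt}) and Theorem \ref{series}, the class $\pi^*D(d^0)-\theta_aE$ is pseudoeffective if and only if $a\notin\Sigma$. Apply Lemma \ref{rational} to the line bundles $H_0,\ldots,H_n,E$ on $\X$. \qed

\section{Undecidability of $q$-ampleness}

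We can now prove the main theorem. The following lemma passes from $q=1$ to larger $q$, and it will be used again for Fano varieties.

\begin{lemma}
\label{fibers}
Let $f:W\to P$ be a morphism of projective varieties, and let $Y\subset P$ be a subvariety. Suppose that the restriction of $f$ over $Y$ is the projection $Y\times\P^r\to Y$, and that all other fibers have dimension less than $r$. Let $L$ be a 2-ample line bundle on $P$. Then $f^*L$ is $(r+1)$-ample if and only if $L|_Y$ is 1-ample.
\end{lemma}

{\bf Proof. }For a coherent sheaf $F$ on $W$, consider the Leray spectral sequence with terms $H^i(P,R^jf_*F\otimes L^{\otimes m})$. For $m$ large, these vanish unless $i\leq2$ and $j\leq r$. So the only possible term of total degree greater than $r+1$ has $(i,j)=(2,r)$. The sheaf $R^rf_*F$ is supported on $Y$, and so it has a finite filtration whose quotients are $O_Y$-modules. If $L|_Y$ is 1-ample, that term therefore vanishes for $m$ large.

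Conversely, let $G$ be a coherent sheaf on $Y$, and let $F=G\boxtimes O(-r-1)$ on $Y\times\P^r$. Then $H^{i+r}(W,F\otimes f^*L^{\otimes m})=H^i(Y,G\otimes L^{\otimes m})$. So if $f^*L$ is $(r+1)$-ample, then $L|_Y$ is 1-ample. \qed

\begin{theorem}
\label{main}
Let $q\geq1$. The following properties of a set $\Sigma\subset\N$ are equivalent.

(1) $\Sigma$ is recursively enumerable.

(2) There are a smooth projective variety $Y$ over $\Q$ and a computable sequence of line bundles $L_a$ on $Y$ such that $\Sigma=\{a:L_a\text{ is $q$-ample}\}$.

In particular, there is a smooth projective variety over $\Q$ on which no algorithm decides whether a line bundle is $q$-ample.
\end{theorem}

{\bf Proof. }Coherent cohomology on a projective variety over $\Q$ can be computed. So searching for the number $N$ in (T1) shows that (2) implies (1).

Assume (1), and take $Z$ and $M_a$ from Corollary \ref{psef}. Write the $M_a$ in terms of a finite list $e_1,\ldots,e_p$ which is closed under change of sign. Then we can arrange that $-M_a=\sum_ib_i(a)e_i$, with computable positive integers $b_i(a)$. Choose a very ample line bundle $B$ on $Z$ such that every $B+e_i$ is ample. Let $Y$, $\rho$, and $L_*$ be as in Theorem \ref{slice}. That theorem shows that the line bundles $A_i=L_*+e_i$ are $\rho$-ample. Define
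\begin{equation}
L_a=\sum_{i=1}^pb_i(a)A_i.
\label{sequence}
\end{equation}
For $k=\sum b_i(a)$, we have $L_a=kL_*-M_a$, and $kB-M_a=\sum b_i(a)(B+e_i)$ is ample. By Theorem \ref{slice}, $L_a$ is 1-ample if and only if $M_a$ is not pseudoeffective, that is, if and only if $a\in\Sigma$.

This proves (2) for $q=1$. Each $L_a$ is 2-ample by Lemma \ref{surface}. For $q>1$, pull the $L_a$ back to $Y\times\P^{q-1}$ and apply Lemma \ref{fibers}. \qed

\begin{corollary}
For each $q\geq1$, there is a computable sequence of line bundles $L_a$ on a smooth projective variety over $\Q$ with the following properties.

(1) The set of $a$ for which $L_a$ is not $q$-ample is not recursively enumerable.

(2) For the $q$-ample terms $L_a$, the least $N$ in (T1) is not bounded by any computable function of $a$.
\end{corollary}

{\bf Proof. }Take $\Sigma$ undecidable in Theorem \ref{main}. If either statement failed, then membership in $\Sigma$ would be decidable. \qed

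Part (1) is the precise sense in which there is no Nakai--Moishezon criterion. Subvarieties, birational models, coverings, and coherent sheaves over $\overline{\Q}$ can be listed, and their intersection numbers can be computed. So for $q\geq 1$, failure of $q$-ampleness cannot be equivalent to the existence of finitely many such objects that satisfy a computable numerical condition.

\section{Fano varieties}

The line bundles (\ref{sequence}) are relatively ample over a surface. In this section we use that property to transfer them to a Fano manifold.

\begin{theorem}
\label{fano}
Let $\Sigma\subset\N$ be recursively enumerable. There are a smooth Fano hypersurface $W$ over $\Q$ in a product of projective spaces, a natural number $q$, and a computable sequence of line bundles on $W$ whose $a$th term is $q$-ample if and only if $a\in\Sigma$. In particular, there is a smooth Fano variety on which $q$-ampleness is undecidable for some $q$.
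\end{theorem}

{\bf Proof. }Take $Y$, $\rho:Y\to S$, and $A_1,\ldots,A_p$ from the case $q=1$ of Theorem \ref{main}. Here $p\geq2$. Compose $\rho$ with a finite morphism $S\to\P^2$ to get $g:Y\to\P^2$. The $A_i$ are $g$-ample, and so there is an integer $c$ such that every $A_i+c\,g^*O(1)$ is ample. Multiplying all the $A_i$ and $c$ by one positive integer does not affect which $L_a$ are 1-ample. So we can assume that these line bundles are very ample. Together with $g$, they give an embedding
$$Y\subset P=\P^2\times(\P^N)^p.$$
The line bundle $L_a$ is the restriction of
$$L_a'=O\Big(-c\sum_i b_i(a),\,b_1(a),\ldots,b_p(a)\Big),$$
which is 2-ample on $P$ by Lemma \ref{surface}.

The variety $Y$ is already embedded in $(\P^N)^p$. Locally over $(\P^N)^p$, its ideal in $P$ is therefore generated by functions on the base and by linear forms on $\P^2$. So $I_Y(1,d,\ldots,d)$ is globally generated for some $d\geq1$. This remains true with the same $d$ if we increase $N$ by linear embeddings, since the new equations are linear. Thus we can assume that
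$$N\geq d,\qquad N>2\dim(Y),\qquad \binom{N+2}{2}>\dim(P).$$

Let $y_0,\ldots,y_N$ be coordinates on one more copy of $\P^N$. Define
$$W=\Big\{\sum_{i\leq j}h_{ij}\,y_iy_j=0\Big\}\subset P\times\P^N,$$
where the $h_{ij}$ are general sections of $I_Y(1,d,\ldots,d)$. Then $W$ contains $Y\times\P^N$, and it is smooth outside $Y\times\P^N$ by Bertini. Along $Y\times\P^N$, the differential of the equation is a general member of a space of sections that generates a twist of the conormal bundle. That bundle has rank $pN+2-\dim(Y)$, which is greater than $\dim(Y)+N$. So the differential vanishes nowhere, and $W$ is smooth. It is connected because it is ample. By adjunction,
$$-K_W=O(2,\,N+1-d,\ldots,N+1-d,\,N-1),$$
and so $W$ is Fano.

There are more than $\dim(P)$ sections $h_{ij}$, and so they have no common zero outside $Y$. Thus the projection $f:W\to P$ has fiber $\P^N$ over each point of $Y$, and a quadric of dimension $N-1$ over every other point. By Lemma \ref{fibers}, $f^*L_a'$ is $(N+1)$-ample if and only if $L_a$ is 1-ample on $Y$, that is, if and only if $a\in\Sigma$. \qed

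One can decide whether an integer point satisfies a finite Boolean combination of polynomial inequalities with real algebraic coefficients. So, for $\Sigma$ undecidable, the $q$-ample cone of $W$ has no description of that kind.

\section{Questions}

Our varieties have large dimension, which we have not tried to estimate. On a surface, 1-ampleness of $L$ means that $-L$ is not pseudoeffective, and the construction above says nothing about that case.

{\bf Question. }What is the smallest dimension in which 1-ampleness is undecidable? Is it decidable on surfaces, or on 3-folds?

The number $q$ in Theorem \ref{fano} is also large, because it includes the dimension of the special fibers of $W\to P$.

{\bf Question. }Is 1-ampleness decidable on every smooth Fano variety? Is the 1-ample cone of such a variety semialgebraic?

\end{document}
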